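\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\nb}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\mz}{\setminus\{0\}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Point singularities of 3D stationary Navier-Stokes flows near Landau solutions of any size}
\author{Claude}
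\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a stationary Navier-Stokes flow in a punctured ball which is close in weak $L^3$ to a Landau solution of arbitrary size is asymptotic to a Landau solution, and we identify the optimal exponent of the remainder. The proof rests on the nondegeneracy of every Landau solution. For small flows we compute the exponent to leading order and find that the remainder can be unbounded.

{\it Keywords}: stationary Navier-Stokes equations, point singularity, Landau solution, nondegeneracy, optimal rate.
\end{abstract}

\section{Introduction}

We study isolated singularities of solutions of
\begin{equation}\label{NS}
-\Delta u+(u\cdot\nb)u+\nb p=0,\qquad \div u=0
\end{equation}
in three dimensions. By a \emph{solution} in an open set $\Omega$ we mean a very weak solution: a divergence free field $u\in L^2_{loc}(\Omega)$ such that $\int u\cdot\Delta\phi+u_iu_j\pd_j\phi_i=0$ for all divergence free $\phi\in C_c^\infty(\Omega)$. We write $B_R=\{|x|<R\}$, $r=|x|$ and $n=x/r$.

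Conditions under which the singularity of a solution in $B_2\mz$ is removable were found by Dyer-Edmunds \cite{DE}, Shapiro \cite{Sh}, Choe-Kim \cite{CK} and Kim-Kozono \cite{KK}. It suffices, for instance, that $u=o(|x|^{-1})$. The borderline assumption
\begin{equation}\label{bound}
|u(x)|\le C_*|x|^{-1}
\end{equation}
is invariant under the scaling $u_\lambda(x)=\lambda u(\lambda x)$, and it allows a point force at the origin. This \emph{force} of $u$ is the vector
\begin{equation}\label{force}
b=\int_{|x|=R}T(u,p)\,n,\qquad T(u,p)=pI+u\otimes u-\nb u-(\nb u)^T ,
\end{equation}
which does not depend on $R$.

For each $b\in\R^3$, Landau \cite{La} found a $(-1)$-homogeneous solution $U^b$ with force $b$. If $b=|b|e_3$, let $\e\in[0,1)$ be defined by
\begin{equation}\label{beps}
|b|=16\pi\sum_{k\ge0}\Big(\frac43-\frac1{2k+3}\Big)\e^{2k+1},
\end{equation}
and define on the unit sphere
\begin{equation}\label{rho}
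\rho=\frac{2(1-\e^2)}{(1-\e n_3)^2},\qquad A=\nb_{\Sp}\log\rho .
\end{equation}
Then $U^b=r^{-1}((\rho-2)n+A)$, with pressure $P^b=r^{-2}(\rho-2-\frac12|A|^2)$. Other directions of $b$ are obtained by rotation, and $(U^b,P^b)$ is smooth in $b$. \v Sver\'ak \cite{Sv} proved that there are no other smooth $(-1)$-homogeneous solutions in $\R^3\mz$.

Miura and Tsai \cite[Theorem 1.1]{MT} proved that for $1<q<3$, if \eqref{bound} holds in $B_2\mz$ with $C_*\le C_*(q)$, then
\begin{equation}\label{MT}
\norm{u-U^b}_{W^{1,q}(B_1)}+\sup_{B_1}|x|^{3/q-1}|u-U^b|\le CC_* .
\end{equation}
Their constant $C_*(q)$ is small and tends to zero as $q\to3$, and they raised the question whether $u-U^b$ is bounded. The corresponding theorem at infinity is due to Korolev-\v Sver\'ak \cite{KS}. It was recently sharpened by Jia-\v Sver\'ak \cite{JS}, who obtained the remainder $O(|x|^{-2})$ for small exterior flows by computing eigenvalues of the linearized operator.

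Much less is known near a large Landau solution. Kwon-Tsai \cite{KT} asked whether axisymmetric discretely self-similar solutions bifurcate from it. They showed that swirl does not help, and gave numerical evidence against bifurcation. Shi-Zhang \cite{SZ} determined the $(-1)$-homogeneous kernel of the linearized operator for every $b$. They deduced rigidity for discretely self-similar solutions with factor close to $1$, and for rotated self-similar solutions with slow or fast rotation. Steady power-law perturbations of the Landau jet have also been studied in fluid mechanics, see e.g.\ \cite{SH}.

In this article we extend the theorem of Miura and Tsai from a neighborhood of zero to a neighborhood of the whole Landau family, with the optimal exponent. To state the result, consider the linearized system
\begin{equation}\label{lin}
\div S_b(w,\pi)=0,\qquad \div w=0\qquad\text{in }\R^3\mz,
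\end{equation}
where $S_b(w,\pi)=\pi I+U^b\otimes w+w\otimes U^b-\nb w-(\nb w)^T$. We call $\al\in\mathbb C$ an \emph{exponent} of $U^b$ if \eqref{lin} has a smooth solution $(r^{\al-1}\Phi(n),r^{\al-2}\Pi(n))$ with $\Phi\not\equiv0$. Put
\[
\ga_b=1-\min\{\Re\al:\ \al\text{ is an exponent of }U^b,\ \Re\al>0\}.
\]
We will see in Section 2 that the minimum exists and that $-1<\ga_b<1$. Our main theorem is the following.

\begin{theorem}\label{th1}
{\rm(i)} For every $b_0\in\R^3$ there is $\delta=\delta(b_0)>0$ with the following property. Let $u$ be a solution in $B_2\mz$ with
\begin{equation}\label{close}
\eta:=\sup_{0<|x|<2}|x|\,|u(x)-U^{b_0}(x)|\le\delta,
\end{equation}
and let $b$ be its force. Then $|b-b_0|\le C(b_0)\eta$, and for every $\ga\in(\ga_b,1)$,
\begin{equation}\label{rate}
|u-U^b|+|x|\,|\nb(u-U^b)|\le C\eta\,|x|^{-\ga}\qquad\text{in }B_1\mz,
\end{equation}
where $C=C(b_0,b,\ga)$. In particular $u-U^b\in W^{1,q}(B_1)$ for $1\le q<3/(1+\ga_b)$.

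{\rm(ii)} For every $b\in\R^3$ and $\eta>0$ there is a solution $u$ in $B_2\mz$ with force $b$ such that $|x||u-U^b|\le\eta$ and
\[
0<\limsup_{x\to0}|x|^{\ga_b}|u-U^b|<\infty .
\]
If $\ga_b>0$, then for this solution $u-U^b\notin W^{1,3/(1+\ga_b)}(B_1)$.
\end{theorem}

In the setting of \cite{MT} we can reach the endpoint $\ga=\ga_b$ and compute it.

\begin{theorem}\label{th2}
There are absolute constants $c_0,C>0$ such that, if a solution $u$ in $B_2\mz$ satisfies \eqref{bound} with $C_*\le c_0$, then in $B_1\mz$
\begin{equation}\label{expansion}
\big|u-U^b-r^{-\ga_b}\Phi_\perp(n)-r^{\ga_b'}\Phi_\parallel(n)\big|\le CC_*r^{1/2}
\end{equation}
for some smooth fields $\Phi_\perp,\Phi_\parallel$ on $\Sp$ bounded by $CC_*$. Here $\ga_b'$ depends only on $|b|$, and
\begin{equation}\label{715}
\ga_b=\frac7{15}\Big(\frac{|b|}{16\pi}\Big)^2+O(|b|^4),\qquad
\ga_b'=\frac85\Big(\frac{|b|}{16\pi}\Big)^2+O(|b|^4).
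\end{equation}
If $u$ is axisymmetric, then $\Phi_\perp=0$.
\end{theorem}

Since $\ga_b>0$ for small $b\ne0$, Theorem \ref{th1}(ii) answers the question of Miura and Tsai in the negative: \emph{$u-U^b$ can be unbounded, however small $C_*$ is.} It is bounded for small axisymmetric flows. The degeneration of their constant is also unavoidable. The supremum of those $C_*$ for which \eqref{bound} implies $u-U^b\in W^{1,q}(B_1)$ equals
\begin{equation}\label{threshold}
(1+o(1))\sqrt{80(3-q)/7}\qquad\text{as }q\to3_- .
\end{equation}

As in \cite{MT}, the pointwise hypothesis can be replaced by one in weak $L^3$.

\begin{theorem}\label{th3}
Given $b_0$, there are $\delta_1,C>0$ such that every solution $u$ in $B_{2.1}\mz$ with $\norm{u-U^{b_0}}_{L^3_{wk}(B_{2.1})}\le\delta_1$ satisfies \eqref{close}, with $\eta\le C\norm{u-U^{b_0}}_{L^3_{wk}(B_{2.1})}$.
\end{theorem}

The arguments of \cite{MT,KS,JS} treat the terms containing $U^b$ as perturbations of the Stokes operator, which requires $b$ to be small. The new ingredient here holds for all $b$.

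\begin{theorem}[Nondegeneracy]\label{th4}
For every $b\in\R^3$, the only exponent of $U^b$ on the imaginary axis is $\al=0$. Every solution of \eqref{lin} for which $rw$ and $r^2\pi$ are polynomials in $\log r$ with coefficients in $C^\infty(\Sp)$ has the form $c\cdot\pd_b(U^b,P^b)$ with a constant vector $c$.
\end{theorem}

The $(-1)$-homogeneous case of the second assertion is the result of \cite{SZ} mentioned above. The main point is to exclude $\al=i\sigma\neq0$. We use the description of Landau solutions by conformal metrics on $\Sp$ from \cite{Sv}. We test the linearized system with the tangential velocity divided by $\rho$, eliminating the pressure in the manner of Kozlov-Maz'ya-Schwab \cite{KMS}, and we add a suitable multiple of the equation for the radial vorticity. The resulting quadratic form turns out to dominate a sum of squares. Theorem \ref{th1}(i) then follows the scheme of \cite{MT}: the point forces cancel in the equation for $u-U^b$, and one combines existence in a small space with uniqueness in a large one. For Theorem \ref{th2} we perturb an eigenvalue, as \cite{JS} does at infinity.

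Our first application needs no reference solution $U^{b_0}$ and allows any $C_*$.

\begin{corollary}\label{cor1}
For every $C_*>0$ there is $\delta'=\delta'(C_*)>0$ such that, if a solution $u$ in $B_2\mz$ satisfies \eqref{bound} and
\[
\limsup_{x\to0}|x|\,|u+(x\cdot\nb)u|\le\delta',
\]
then $u-U^b=O(|x|^{-\ga})$ as $x\to0$ for every $\ga>\ga_b$.
\end{corollary}

Conversely, if $u-U^b=o(|x|^{-1})$, the $\limsup$ above is zero by interior estimates. So the condition is necessary as well as sufficient. The second application concerns the following problem from \cite{Sv}.

\begin{conjecture}\label{conj}
Every solution in $\R^3\mz$ which satisfies \eqref{bound} is a Landau solution.
\end{conjecture}

This is known for small $C_*$ \cite{KS,MT}. In dimensions four and higher, all solutions with this bound vanish \cite{BGLWX}.

\begin{corollary}\label{cor2}
A solution $u$ in $\R^3\mz$ satisfying \eqref{bound} is a Landau solution if either
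\begin{enumerate}
\item[\rm(i)] $\sup|x||u-U^{b_0}|\le\delta(b_0)$ for some $b_0\in\R^3$, or
\item[\rm(ii)] $\sup|x||u+(x\cdot\nb)u|\le\delta'(C_*)$.
\end{enumerate}
\end{corollary}

By (i), no solutions in the class \eqref{bound} bifurcate from the Landau family, whatever their symmetry or scaling factor. This settles the bifurcation question of \cite{KT}. We do not prove Conjecture \ref{conj} itself: solutions far from the Landau family are not excluded. If the conjecture holds, a blow-up argument shows that the hypothesis of Corollary \ref{cor1} is always satisfied. We also do not determine the sign of $\ga_b$ for large $b$.

\section{Preliminaries}

This section contains interior estimates, the linear theory in weighted spaces, and the form of the equations on the sphere.

\begin{lemma}\label{lem-int}
{\rm(i)} Let $u,u'$ be solutions in $B_1$ bounded by $M$. Then they are smooth, and the differences $w=u-u'$, $\pi=p-p'$ satisfy, for every $k$,
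\[
\norm{w}_{C^k(B_{1/2})}+\norm{\nb\pi}_{C^k(B_{1/2})}\le C(k,M)\norm{w}_{L^2(B_1)} .
\]
{\rm(ii)} A solution in $B_2\mz$ satisfying \eqref{bound} has a smooth pressure $p$. Its force is well defined, and $|b|\le C(C_*)$.
\end{lemma}

Part (ii) is contained in \cite[Lemma 2.3]{MT} and its proof. Part (i) follows by repeated use of the interior Stokes estimate without pressure \cite[Theorem 2.2]{ST}, first for $u$ and $u'$, and then for $-\Delta w+\nb\pi=-\div(u\otimes w+w\otimes u')$. By scaling, two solutions in $B_2\mz$ which satisfy \eqref{bound} obey
\begin{equation}\label{interior}
|x|^k|\nb^kw(x)|+|x|^{k+2}|\nb^{k+1}\pi(x)|\le C(k,C_*)\sup_{|y-x|<|x|/4}|w(y)|,\qquad 0<|x|\le\tfrac32 .
\end{equation}
We normalize $\pi$ to have mean zero on the unit sphere.

Let $t=\log r$, and identify $\R^3\mz$ with the cylinder $Z=\R\times\Sp$. For $a\in\R$ put $\norm w_a=\norm{r^{1-a}w}_{H^2(Z)}$, and define the Hilbert spaces
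\begin{align*}
X_a&=\{(w,\pi):\ r^{1-a}w\in H^2(Z),\ r^{2-a}\pi\in H^1(Z)\},\\
Y_a&=\{(g,k):\ r^{3-a}g\in L^2(Z),\ r^{2-a}k\in H^1(Z)\}.
\end{align*}
Since $H^2(Z)$ is an algebra contained in $L^\infty$,
\begin{equation}\label{alg}
|w(x)|\le C\norm w_a\,r^{a-1},\qquad
\norm{(\div(w\otimes w'),0)}_{Y_{a+a'}}\le C\norm w_a\norm{w'}_{a'} .
\end{equation}
An element of one of these spaces which vanishes for large $r$ belongs to the corresponding spaces with smaller $a$.

Let $L_b(w,\pi)=(\div S_b(w,\pi),\div w)$. Applying $L_b$ to $(r^{\al-1}\Phi,r^{\al-2}\Pi)$ and setting $r=1$ defines an operator $\hat L_b(\al):H^2\times H^1\to L^2\times H^1$ on $\Sp$, which is polynomial in $\al$. In the half plane $\Re\al<2$ its eigenvalues are exactly the exponents, because $w=0$ forces $\pi$ to be constant. On $Z$ the system is translation invariant and elliptic in the sense of Douglis-Nirenberg. Hence the theory of Kondrat'ev \cite{Ko} applies; see \cite{LM} and \cite[Chapter 3]{NP} for systems.

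\begin{lemma}\label{lem-K}
{\rm(i)} $\hat L_b(\al)^{-1}$ is meromorphic, with finitely many poles (the eigenvalues) in each vertical strip.

{\rm(ii)} If no eigenvalue has real part $a$, then $L_b:X_a\to Y_a$ has a bounded inverse $R_a$.

{\rm(iii)} If $a<a'$ are two such numbers and $H\in Y_a\cap Y_{a'}$, then $R_aH-R_{a'}H$ is, up to sign, the sum of the residues of $\operatorname{diag}(r^{\al-1},r^{\al-2})\hat L_b(\al)^{-1}\hat H(\al)$ in $a<\Re\al<a'$. Here $\hat H$ is the Mellin transform of $H$. Each residue is a solution $(r^{\al-1}\Phi,r^{\al-2}\Pi)$ of \eqref{lin}, with $\Phi,\Pi$ polynomials in $t$ with smooth coefficients.
\end{lemma}

In the rest of this section and in Subsection \ref{sec-nd}, $b=|b|e_3$, and derivatives and integrals of fields on $\Sp$ are intrinsic. For a tangent field $X$ let $JX=n\times X$ and $\curl X=-\div JX$. Thus
\[
\curl(fX)=f\curl X+J\nb f\cdot X,\qquad \int J\nb f\cdot X=-\int f\curl X .
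\]
From \eqref{rho} one has $\curl A=0$ and
\begin{equation}\label{liouville}
\div A=2-\rho .
\end{equation}
As observed in \cite{Sv}, this says that $\rho/2$ times the round metric has curvature $1$.

\begin{lemma}\label{lem-sys}
Let $V$ be tangent to $\Sp$ and $\Omega=\curl V$. The field $w=r^{\al-1}(fn+V)$ solves \eqref{lin} with a pressure of degree $\al-2$ if and only if, for some function $K$ on $\Sp$,
\begin{gather}
(1+\al)f+\div V=0,\label{C}\\
\al(\rho-1-\al)V+J(\Omega A-\nb\Omega)+\nb K=0,\label{T}\\
(\al-2)K+2\al(\rho-\al)f-\al A\cdot V+\div(\rho V+fA-\nb f)=0.\label{R}
\end{gather}
\end{lemma}

\begin{proof}
Write $u=r^{-1}(Fn+v)$ with $v$ tangential, and put $h=r^2(p+\frac12|u|^2)$, $\Lambda=v_t-\nb F$ and $\Omega=\curl v$. The vorticity is $\omega=r^{-2}(\Omega n+J\Lambda)$. The form $\nb\times\omega+\omega\times u+\nb(p+\frac12|u|^2)=0$ of \eqref{NS} gives
\begin{gather*}
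F_t+F+\div v=0,\\
-\Lambda_t+(1+F)\Lambda+J(\Omega v-\nb\Omega)+\nb h=0,\qquad
\div\Lambda-\Lambda\cdot v+h_t-2h=0 .
\end{gather*}
For $U^b$ we have $F=\rho-2$, $v=A$, $\Lambda=-\nb\rho$ and $\Omega=0$. A perturbation $e^{\al t}(f,V,h')$ of $(F,v,h)$ therefore satisfies \eqref{C} and, with $\Omega=\curl V$,
\begin{gather*}
(\rho-1-\al)(\al V-\nb f)-f\nb\rho+J(\Omega A-\nb\Omega)+\nb h'=0,\\
\div(\al V-\nb f)-(\al V-\nb f)\cdot A+\nb\rho\cdot V+(\al-2)h'=0 .
\end{gather*}
Put $K=h'-(\rho-1-\al)f$. The first line is \eqref{T}. The second becomes \eqref{R} by \eqref{C} and \eqref{liouville}.
\end{proof}

The next lemma, together with Lemma \ref{lem-K}(i), shows that $\ga_b$ is well defined and lies in $(-1,1)$.

\begin{lemma}\label{lem-exist}
Every $U^b$ has an exponent in the interval $(0,2)$.
\end{lemma}

\begin{proof}
If $b=0$, constant fields give $\al=1$. Let $\e>0$. Take $f=K=0$ and let $V$ be axisymmetric and azimuthal. Then \eqref{C} and \eqref{R} hold, and for real $\al$ equation \eqref{T} is the Euler-Lagrange equation of
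\[
I_\al(V)=\int\rho^{-1}\big(|\curl V|^2+\al(\rho-1-\al)|V|^2\big).
\]
The lowest eigenvalue of $I_\al$ on this class is continuous in $\al$ and positive at $\al=0$. It is negative at $\al=2$, since
\[
I_2(J\nb n_3)=\int\big(2(1-n_3^2)+\rho^{-1}(10n_3^2-6)\big)=-\frac{16\pi\e^2}{3(1-\e^2)} .
\]
So it vanishes in between.
\end{proof}

Finally we record some identities for tangent fields. Define the trace free symmetric tensors
\[
\D X=\nb X+(\nb X)^T-(\div X)I,\qquad X\circ Y=X\otimes Y+Y\otimes X-(X\cdot Y)I .
\]
Then
\begin{gather}
\div\D X=\nb\div X+J\nb\curl X+2X,\label{id-a}\\
\nb(X\cdot Y)+J\nb(JX\cdot Y)=(\D Y)X+(\div X)Y-(\curl X)JY,\label{id-b}\\
\D(fX)=f\D X+\nb f\circ X,\quad \D(JX)=J\D X,\quad J(X\circ Y)=X\circ JY .\label{id-c}
\end{gather}
The first is the Bochner formula. The others are pointwise identities of order at most one, so it suffices to check them in the plane $\mathbb C$. There $J=i$, $\D X=2\bar\pd X$, $X\circ Y=XY$, $\div X+i\curl X=2\pd X$, and \eqref{id-b} is the product rule for $2\bar\pd(\bar XY)$. Since $\rho^{-1/2}$ is an affine function of $n_3$, its Hessian is a multiple of the metric, which gives
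\begin{equation}\label{DA}
\D A=\tfrac12A\circ A .
\end{equation}

\section{Proof of main theorem}

We first prove Theorem \ref{th4}. We then deduce the two parts of Theorem \ref{th1}, and finally the remaining statements.

\subsection{Nondegeneracy}\label{sec-nd}

For a tangent field $W$ on $\Sp$ put $\mu=A\cdot W$, $\nu=JA\cdot W$, $E=\D W$, and
\[
d_k=\rho^{-k}\div(\rho^kW)=\div W+k\mu,\qquad c_k=\rho^{-k}\curl(\rho^kW)=\curl W+k\nu .
\]
Put also
\[
\xi=\nb d_1+\rho W,\qquad \zeta=J\nb c_1 .
\]
Fields may be complex, and the dot product is bilinear. The heart of the proof is the evaluation of the three forms
\begin{align*}
Q_0&=\Re\int\rho\big(\xi\cdot\nb\bar d_0+\nb c_1\cdot\nb\bar c_2+2|c_1|^2\big),\\
Q_1&=-\Im\int\rho\big(\mu\bar d_1+\nu\bar c_1\big),\\
Q_2&=\Re\int\rho\big((3-\rho)|W|^2+|c_1|^2+(d_0+d_1)\bar d_0+c_1\bar c_2\big).
\end{align*}

\begin{lemma}\label{lem-sq}
For every smooth $W$,
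\begin{align}
Q_0&=\int\rho\big(|\xi|^2+|\zeta|^2+\tfrac14(\rho+2)|E|^2\big),\label{Q0}\\
Q_1&=\Im\int\rho\,EA\cdot\bar W,\label{Q1}\\
Q_2&=\int\rho\big(3|W|^2+\tfrac12|E|^2+|d_{1/2}|^2+|c_{1/2}|^2+\tfrac14|A|^2|W|^2\big).\label{Q2}
\end{align}
\end{lemma}

\begin{proof}
Apply \eqref{id-b} to $(X,Y)=(A,W)$ and to $(W,A)$. By \eqref{liouville}, \eqref{DA} and $(A\circ A)W=\mu A-\nu JA$,
\begin{align}
\nb\mu+J\nb\nu&=EA+(2-\rho)W,\label{I1}\\
N:=\nb\mu-J\nb\nu&=d_{1/2}A-c_{1/2}JA .\label{I2}
\end{align}
Combining \eqref{id-a} and \eqref{I1} gives
\begin{equation}\label{I3}
\div(\rho E)=\rho(\xi+\zeta).
\end{equation}
Applying $\D$ to the right side of \eqref{I2}, and using \eqref{id-c} and \eqref{DA}, we find
\[
\D N=A\circ\big(\nb d_{1/2}-J\nb c_{1/2}+\tfrac12N\big)=A\circ(\nb d_1-\zeta).
\]
Hence
\begin{equation}\label{I4}
\D\big(N+(\rho+2)W\big)=A\circ(\xi-\zeta)+(\rho+2)E .
\end{equation}

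Identity \eqref{Q1} is the imaginary part of \eqref{I1} integrated against $\rho\bar W$. Both sides of \eqref{Q0} and \eqref{Q2} split into the contributions of $\Re W$ and $\Im W$, so from now on $W$ is real.

Let $W_1=\nb\mu+\rho W$ and $W_2=J\nb\nu-2W$. We have $\nb d_0=\xi-W_1$, $J\nb c_2=\zeta+J\nb\nu$ and $\int\rho c_1^2=-\int\rho\zeta\cdot W$. Therefore
\begin{align*}
Q_0-\int\rho(|\xi|^2+|\zeta|^2)&=\int\rho(-\xi\cdot W_1+\zeta\cdot W_2)\\
&=-\frac12\int\rho(\xi+\zeta)\cdot(W_1-W_2)-\frac12\int\rho(\xi-\zeta)\cdot(W_1+W_2).
\end{align*}
Here $W_1+W_2=EA$ by \eqref{I1}, and $W_1-W_2=N+(\rho+2)W$. By \eqref{I3} and \eqref{I4}, the first term in the last line equals
\[
\frac14\int\rho\,E:\D(W_1-W_2)=\frac12\int\rho\,EA\cdot(\xi-\zeta)+\frac14\int\rho(\rho+2)|E|^2 .
\]
The terms containing $EA$ cancel, and \eqref{Q0} follows.

Next, integrate \eqref{I3} against $W$ and \eqref{I2} against $\rho W$. This gives
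\[
\int\rho(d_1^2+c_1^2)=\int\rho\big(\rho|W|^2+\tfrac12|E|^2\big),\qquad
\int\rho(d_1\mu-c_1\nu)=\frac14\int\rho(\mu^2-\nu^2).
\]
Insert these in the pointwise identity
\[
c_1^2+(d_0+d_1)d_0+c_1c_2=(d_1^2+c_1^2)+(d_{1/2}^2+c_{1/2}^2)-2(d_1\mu-c_1\nu)+\tfrac34\mu^2-\tfrac14\nu^2 .
\]
Since $\mu^2+\nu^2=|A|^2|W|^2$, we obtain \eqref{Q2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Let $(f,V,K)$ solve \eqref{C}--\eqref{R} with $\al=i\sigma$, $\sigma\in\R$. Put $W=V/\rho$ and $m=(1+\al)(2-\al)$. Then $(1+\al)f=-\rho d_1$ and $\Omega=\rho c_1$. Equation \eqref{T}, its curl, and $(1+\al)$ times \eqref{R} read
\begin{gather}
\al(\rho-1-\al)\rho W-\rho\zeta+\nb K=0,\label{T2}\\
\al\rho^2c_2-\al(1+\al)\rho c_1-\div(\rho\nb c_1)=0,\label{V2}\\
mK=\div(\rho\xi)-\al\rho^2d_0-\al\rho\mu+\al^2\rho(d_0+d_1).\label{R2}
\end{gather}
For the last one we used $d_2-2d_1=-d_0$ and $2d_1-\mu=d_0+d_1$.

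Integrate \eqref{T2} against $m\bar W$, and substitute \eqref{R2} in $m\int\nb K\cdot\bar W=-\int mK\bar d_0$. Then add \eqref{V2} integrated against $\bar c_2$. The result is
\begin{align*}
0=\int\rho\Big(&m\al(\rho-1-\al)|W|^2+m|c_1|^2+\xi\cdot\nb\bar d_0+\nb c_1\cdot\nb\bar c_2\\
&+\al\rho(|d_0|^2+|c_2|^2)+\al(\mu\bar d_0-c_1\bar c_2)-\al^2\big((d_0+d_1)\bar d_0+c_1\bar c_2\big)\Big).
\end{align*}
We have
\begin{gather*}
\Re m=2+\sigma^2,\qquad \Re\big(m\al(\rho-1-\al)\big)=\sigma^2(3+\sigma^2-\rho),\\
\Im(\mu\bar d_0-c_1\bar c_2)=\Im(\mu\bar d_1+\nu\bar c_1).
\end{gather*}
So the real part of the identity is
\[
0=Q_0+\sigma Q_1+\sigma^2Q_2+\sigma^4\int\rho|W|^2 .
\]
As $E$ is symmetric and trace free, $|EA|^2=\frac12|E|^2|A|^2$. Thus \eqref{Q1} gives
\[
|\sigma Q_1|\le\int\rho\big(\tfrac12|E|^2+\tfrac14\sigma^2|A|^2|W|^2\big),
\]
and by \eqref{Q0} and \eqref{Q2},
\begin{equation}\label{key}
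0\ge\int\rho\Big(|\xi|^2+|\zeta|^2+\tfrac14\rho|E|^2+(3\sigma^2+\sigma^4)|W|^2\Big).
\end{equation}
If $\sigma\ne0$, then $W=0$ and hence $f=0$. This proves the first assertion.

If $\sigma=0$, then \eqref{key} gives $\xi=0$. So $V=-\nb d_1$, $f=-\rho d_1$ and $-\Delta d_1=\rho d_1$. The last equation says that $d_1$ is an eigenfunction with eigenvalue $2$ for the curvature $1$ metric mentioned after \eqref{liouville}. Hence the space of solutions has dimension at most three. On the other hand, $c\cdot\pd_b(U^b,P^b)$ solves \eqref{lin}, and differentiating \eqref{force} shows that its flux $\int_{|x|=R}S_b\,n$ equals $c$. These are therefore all the solutions with $\al=0$.

Suppose finally that there is a solution of degree at least one in $t$. Differentiating $(rw,r^2\pi)$ in $t$, we may assume that the degree is one. The coefficient of $t$ is then a solution with $\al=0$, so it equals $c\cdot\pd_b(U^b,P^b)$ with $c\ne0$. The flux of $S_b(w,\pi)$ through $|x|=e^t$ is $ct$ plus a constant. Since $\div S_b(w,\pi)=0$, this is impossible.
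\end{proof}

\subsection{Pointwise bound}\label{sec-pt}

Here we prove Theorem \ref{th1}(i). By Theorem \ref{th4} and Lemma \ref{lem-K}(i), we can fix $a\in(0,1)$ so that $0$ is the only eigenvalue of $\hat L_{b_0}$ with $|\Re\al|\le a$. Let $R_{\pm a}$ be the corresponding inverses of $L_{b_0}$.

\begin{lemma}\label{lem-flux}
Let $g,k\in C_c^\infty(\R^3\mz)$ with $\int g\,dx=0$, and let $G$ be a tensor field with $r^{2-a}G$ and $r^{2+a}G$ in $H^1(Z)$. Then $R_a(g-\div G,k)=R_{-a}(g-\div G,k)$.
\end{lemma}

\begin{proof}
Call the two sides $(w_+,\pi_+)$ and $(w_-,\pi_-)$. By Lemma \ref{lem-K}(iii) and Theorem \ref{th4}, their difference is $c\cdot\pd_b(U^b,P^b)|_{b=b_0}$ for some $c$. The fluxes
\[
F_\pm(t)=\int_{|x|=e^t}\big(S_{b_0}(w_\pm,\pi_\pm)+G\big)n
\]
satisfy $F_+-F_-=c$ and $e^{\mp at}F_\pm\in L^2(\R)$. By the equation, $F_\pm(t)=C_\pm+\int_{|x|<e^t}g$ with constants $C_\pm$. Letting $t\to-\infty$ shows $C_+=0$, and letting $t\to\infty$ shows $C_-=0$. Hence $c=0$.
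\end{proof}

Let $u$ satisfy \eqref{close} with $\delta\le1$. Applying \eqref{interior} to $u-U^{b_0}$ gives $|b-b_0|\le C\eta$. Put $w=u-U^b$ and $\pi=p-P^b$. By \eqref{interior} again, $rw$, $r^2\pi$ and $r(u-U^{b_0})$ are $O(\eta)$ in $r\le3/2$, together with their derivatives on $Z$.

\medskip
{\it Step 1: a first gain.} Take cut-off functions $\chi,\tilde\chi$ with $\chi=1$ on $B_1$, $\operatorname{supp}\chi\subset B_{5/4}$, $\tilde\chi=1$ on $B_{5/4}$ and $\operatorname{supp}\tilde\chi\subset B_{3/2}$. For a vector field $y$ define
\[
G(y)=\tilde\chi\,\big((u-U^{b_0})\otimes y+y\otimes(U^b-U^{b_0})\big).
\]
Then
\begin{equation}\label{small}
\norm{r^{2\mp a}G(y)}_{H^1(Z)}\le C\eta\norm y_{\pm a}.
\end{equation}
In $B_{5/4}\mz$ we have $S_{b_0}(w,\pi)+G(w)=T(u,p)-T(U^b,P^b)$. This tensor is divergence free, and its flux is zero by the choice of $b$. Consequently
\[
L_{b_0}(\chi w,\chi\pi)=(g-\div G(\chi w),\,k),
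\]
where $g$ and $k=w\cdot\nb\chi$ are smooth, supported in $1\le r\le5/4$, of size $O(\eta)$ in $C^1$, and $\int g=0$.

If $\delta$ is small, \eqref{small} shows that, for either sign, the map
\[
(y,\varpi)\mapsto R_{\pm a}(g-\div G(y),k)
\]
is a contraction of $X_{\pm a}$. The fixed point in $X_{-a}$ is $(\chi w,\chi\pi)$. Let $(y,\varpi)$ be the fixed point in $X_a$; its norm is at most $C\eta$. Since $G(y)$ vanishes for $r>3/2$, Lemma \ref{lem-flux} applies. It shows that $(y,\varpi)$ lies in $X_{-a}$ and is a fixed point there too. By uniqueness,
\begin{equation}\label{gain}
\norm{(\chi w,\chi\pi)}_{X_a}\le C\eta .
\end{equation}

\medskip
{\it Step 2: iteration.} We now linearize at $U^b$:
\begin{equation}\label{Lb}
L_b(\chi w,\chi\pi)=\big(g'-\div(\chi w\otimes\chi w),\,k\big),
\end{equation}
where $g'$ has the same support and size as $g$. Suppose $(\chi w,\chi\pi)$ is $O(\eta)$ in $X_{a'}$, and let $0<a'<a''\le2a'$ with $a''<1-\ga_b$. By \eqref{alg}, the right side of \eqref{Lb} is $O(\eta)$ in $Y_{2a'}$, and hence in $Y_{a'}\cap Y_{a''}$. By the definition of $\ga_b$, there is no eigenvalue with $a'\le\Re\al\le a''$. So Lemma \ref{lem-K} shows that $(\chi w,\chi\pi)$ is $O(\eta)$ in $X_{a''}$.

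Starting from \eqref{gain}, with $a$ decreased if necessary, we reach $X_{1-\ga}$ in finitely many steps. Now \eqref{rate} follows from \eqref{alg} and \eqref{interior}. \hfill$\square$

\medskip
{\it Remark.} Step 1 also works in $|x|>1$, with cut-off functions equal to $1$ near infinity, $\pi$ normalized to vanish at infinity, and the roles of $a$ and $-a$ exchanged. Thus an exterior solution with $\sup|x||u-U^{b_0}|$ sufficiently small satisfies $u-U^b=O(|x|^{-1-a})$ at infinity. This extends the leading order asymptotics of \cite{KS} to large Landau solutions.

\subsection{Optimality}

We prove Theorem \ref{th1}(ii). Let $\al$ be an exponent with real part $a_*=1-\ga_b$. Let $(w_0,\pi_0)$ be the real part of a corresponding solution of \eqref{lin}, chosen so that $w_0\not\equiv0$. Then $r^{\ga_b}w_0$ is periodic or constant in $t$. Choose $a\in(a_*,2a_*)$ which is not the real part of an eigenvalue, and $\chi_0\in C_c^\infty(\R^3)$ equal to $1$ on $B_2$. With $R_a$ the inverse of $L_b$, consider the equation
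\[
(y,\varpi)=-R_a\big(\div(z\otimes z),0\big),\qquad z=\chi_0(\tau w_0+y).
\]
Since $a/2<a_*$, we have $\norm z_{a/2}\le C(\tau+\norm y_a)$. By \eqref{alg}, for small $\tau>0$ the right side is a contraction of a ball of radius $C\tau^2$ in $X_a$.

For its fixed point, $u=U^b+\tau w_0+y$ solves \eqref{NS} in $B_2\mz$ with pressure $P^b+\tau\pi_0+\varpi$, and $|y|\le C\tau^2r^{a-1}$. Thus $|x||u-U^b|\le C\tau r^{a_*}$. By \eqref{interior}, letting $R\to0$ in \eqref{force} shows that the force of $u$ is $b$. As $y=o(r^{-\ga_b})$, the $\limsup$ in the theorem is positive and finite. If $\ga_b>0$, periodicity shows that $u-U^b\notin L^{3/\ga_b}(B_1)$, and the last claim follows from the Sobolev inequality. \hfill$\square$

\subsection{Proof of Theorem \ref{th2}}

By \eqref{interior}, $|b|\le CC_*$, so $\e$ is small. We take $b=|b|e_3$.

\medskip
{\it Step 1: the eigenvalues near $1$.} Let $b=0$. A solution of \eqref{lin} of the type in Lemma \ref{lem-K}(iii) with $0<\Re\al<2$ has $w=o(r^{-1})$ and $S_0(w,\pi)=o(r^{-2})$ at the origin. It therefore solves the Stokes system across the origin and is smooth. This forces $\al=1$, $w$ constant and $\pi=0$. So the only eigenvalue in this strip is $1$, and it has algebraic multiplicity three.

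The operator $L_b$ commutes with the reflections in $x_1=0$ and $x_2=0$, and the constant fields $e_1,e_2,e_3$ lie in three different parity classes. Moreover $L_b-L_0$ is of lower order, of size $O(\e)$, and analytic in $\e$. Hence, for small $\e$, the inverses $R_{1/2}$ and $R_{3/2}$ are uniformly bounded, and so is $\hat L_b(\al)^{-1}$ on $|\al-1|=\frac14$. By the operator Rouch\'e theorem \cite{GS}, the strip $\frac12\le\Re\al\le\frac32$ contains one simple eigenvalue $\al_j(\e)$ in the class of each $e_j$, and no others.

By simplicity, the $\al_j$ are real and analytic in $\e$. They are even in $\e$ by reflection in $x_3=0$, and $\al_1=\al_2$ by rotation. Write $\al_j=1+\lambda_j\e^2+O(\e^4)$.

\medskip
{\it Step 2: computation of $\lambda_j$.} We use \eqref{C}--\eqref{R}. Let $s=n_3$ and $y=n_j$, where $j=1$ or $3$. Let $\kappa=0$ if $j=1$ and $\kappa=1$ if $j=3$, so that
\[
\nb s\cdot\nb y=\kappa-sy,\qquad \div(s\nb y)=\div(y\nb s)=\kappa-3sy .
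\]
Denote the mean over $\Sp$ by $\av\cdot$. We have
\[
\rho=2+4\e s+\e^2\rho_2+O(\e^3),\quad \rho_2=6s^2-2,\qquad A=2\e(1+\e s)\nb s+O(\e^3).
\]
Normalize the eigenfunction by $\av{fy}=\frac13$, and expand
\[
(f,V,K)=(y,\nb y,0)+\e(f_1,V_1,K_1)+\e^2(f_2,V_2,K_2)+\cdots .
\]
The equations of order $\e$ are
\begin{gather*}
2f_1+\div V_1=0,\qquad 4s\nb y-J\nb\Omega_1+\nb K_1=0,\\
-K_1+2f_1+8sy-2\nb s\cdot\nb y+\div(2V_1+4s\nb y+2y\nb s-\nb f_1)=0 .
\end{gather*}
Their normalized solution is
\[
f_1=\tfrac12(3sy-\kappa),\qquad V_1=\tfrac32y\nb s-\tfrac12s\nb y,\qquad K_1=2(\kappa-sy).
\]
Here $\Omega_1=-2J\nb s\cdot\nb y$, which is $-2n_2$ for $j=1$ and $0$ for $j=3$.

At order $\e^2$, average \eqref{T} against $\nb y$ and \eqref{R} against $y$. By \eqref{C} and the normalization, $f_2$ and $V_2$ drop out, leaving
\begin{align*}
-\tfrac23\lambda_j+2\av{K_2y}+M_1-\av{\Omega_1^2}&=0,\\
-\tfrac23\lambda_j-\av{K_2y}+M_2-M_3-M_1-M_4&=0 .
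\end{align*}
The quantities in these equations are as follows; we use $\av{s^2}=\frac13$, $\av{s^4}=\frac15$ and $\av{s^2n_1^2}=\frac1{15}$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|cc}
 & j=1 & j=3\\ \hline
\av{\Omega_1^2} & 4/3 & 0\\
M_1=\av{(\rho_2\nb y+4sV_1)\cdot\nb y} & -2/3 & 0\\
M_2=\av{2\rho_2y^2+8syf_1} & 4/15 & 32/15\\
M_3=2\av{y\nb s\cdot(V_1+s\nb y)} & 11/15 & 8/15\\
M_4=2\av{(f_1+sy)\nb s\cdot\nb y} & -1/3 & 0
\end{array}
\]
Eliminating $\av{K_2y}$, we get
\[
\lambda_j=M_2-M_3-M_4-\tfrac12\big(M_1+\av{\Omega_1^2}\big),\qquad\text{so}\qquad \lambda_1=-\tfrac7{15},\quad\lambda_3=\tfrac85 .
\]

For small $b$, Theorem \ref{th1}(ii) and \eqref{MT} with $q=5/2$ show that $\ga_b\le1/5$. So there is no exponent with $0<\Re\al<\frac12$, and $\ga_b=1-\al_1$. Put $\ga_b'=\al_3-1$. Then \eqref{715} follows from \eqref{beps}.

\medskip
{\it Step 3: the expansion.} By \eqref{MT} with $q=5/2$, we have $|w|\le CC_*r^{-1/5}$ for $w=u-U^b$. By \eqref{interior}, $(\chi w,\chi\pi)\in X_{1/2}$, and the right side $H$ of \eqref{Lb} is $O(C_*)$ in $Y_{1/2}\cap Y_{3/2}$. Lemma \ref{lem-K}(iii) gives
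\[
\chi w=\sum_{j=1}^3r^{\al_j-1}\Phi_j(n)+w',\qquad\norm{w'}_{3/2}\le CC_* .
\]
Up to sign, $\Phi_j$ is the velocity part of $(2\pi i)^{-1}\oint\hat L_b(\al)^{-1}\hat H_j(\al)\,d\al$. The integral is over $|\al-1|=\frac14$, and $H_j$ is the component of $H$ in the parity class of $e_j$. Thus $\norm{\Phi_j}_{H^2(\Sp)}\le CC_*$, uniformly as $\e\to0$. This proves \eqref{expansion} with $\Phi_\perp=\Phi_1+\Phi_2$ and $\Phi_\parallel=\Phi_3$.

If $u$ is axisymmetric, then $b$ lies along its axis, which we take as the $x_3$-axis. Then $H$ is invariant under rotation by the angle $\pi$ about this axis, while $H_1$ and $H_2$ change sign. Hence $H_1=H_2=0$. \hfill$\square$

\medskip
{\it Proof of \eqref{threshold}.} We have $4\e\le\sup|x||U^b|=4\e+O(\e^2)$. If \eqref{bound} holds with $C_*\le c_0$, then \eqref{expansion} implies $\sup|x||U^b|\le C_*$. So $\ga_b\le\frac7{240}C_*^2+O(C_*^4)$, and $u-U^b\in W^{1,q}(B_1)$ whenever this is less than $3/q-1$. Conversely, choose a small $b$ with $\ga_b=3/q-1$. Theorem \ref{th1}(ii) gives a solution with $C_*=4\e+O(\e^2)$ and $u-U^b\notin W^{1,q}(B_1)$. Both bounds agree with \eqref{threshold}. \hfill$\square$

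\subsection{Proof of Theorem \ref{th3}}

We use the regularity theorem of \cite{KK}, in the form used in \cite{MT}: a solution in $B_2$ with sufficiently small $L^3_{wk}$ norm is bounded in $B_1$ by an absolute constant.

Let $x_0\in B_2\mz$ and $\lambda=\theta|x_0|$ with $\theta\le1/50$. Set $v(x)=\lambda u(x_0+\lambda x)$ and $v'(x)=\lambda U^{b_0}(x_0+\lambda x)$. Both are solutions in $B_2$, and $|v'|\le C(b_0)\theta$ there. If $\theta=\theta(b_0)$ and $\delta_1$ are small, then $v$ is small in $L^3_{wk}(B_2)$, and hence bounded in $B_1$. Lemma \ref{lem-int}(i) yields
\[
\theta|x_0|\,|(u-U^{b_0})(x_0)|\le C\norm{v-v'}_{L^2(B_1)}\le C\norm{u-U^{b_0}}_{L^3_{wk}(B_{2.1})} .
\]
Decreasing $\delta_1$ gives \eqref{close}. \hfill$\square$

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}

Suppose Corollary \ref{cor1} fails for some $C_*$. Then there are counterexamples $u_k$ with $\delta'=1/k$. Their forces are bounded, so we may assume that they converge to some $b_0$. Theorem \ref{th1}(i) cannot apply to any rescaling of $u_k$, and hence $\limsup_{x\to0}|x||u_k-U^{b_0}|\ge\delta(b_0)$. Choose $x_k$ with $|x_k|<k^{-1}$ such that
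\[
|x_k||(u_k-U^{b_0})(x_k)|\ge\tfrac12\delta(b_0),\qquad |x||u_k+(x\cdot\nb)u_k|\le2/k\quad\text{for }|x|\le k|x_k| .
\]
By \eqref{interior}, a subsequence of $|x_k|u_k(|x_k|x)$ converges in $C^\infty_{loc}(\R^3\mz)$. The limit is a $(-1)$-homogeneous solution with force $b_0$, and it differs from $U^{b_0}$ at some point of the unit sphere. This contradicts the theorem of \v Sver\'ak \cite{Sv}, and proves Corollary \ref{cor1}.

For Corollary \ref{cor2}(i) we rescale as in \cite{MT}. All $u_\lambda$ satisfy \eqref{close} and have the same force $b$. Fix $\ga\in(\ga_b,1)$. Applying \eqref{rate} to $u_\lambda$ gives
\[
|(u-U^b)(x)|\le C\lambda^{\ga-1}|x|^{-\ga}\qquad(0<|x|<\lambda).
\]
Letting $\lambda\to\infty$ shows $u=U^b$.

For (ii), suppose that $u_k$ are counterexamples with $\delta'=1/k$ and with forces converging to $b_0$. By (i), there are $x_k\neq0$ with $|x_k||(u_k-U^{b_0})(x_k)|>\delta(b_0)$. Rescaling by $|x_k|$ leads to the same contradiction as above. We take for $\delta'(C_*)$ the smaller of the two constants obtained. \hfill$\square$

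\begin{thebibliography}{99}

\bibitem{BGLWX} J. Bang, C. Gui, H. Liu, Y. Wang and C. Xie, Rigidity of steady solutions to the Navier-Stokes equations in high dimensions and its applications, arXiv:2306.05184.

\bibitem{CK} H. J. Choe and H. Kim, Isolated singularity for the stationary Navier-Stokes system, J. Math. Fluid Mech. 2 (2000), 151--184.

\bibitem{DE} R. H. Dyer and D. E. Edmunds, Removable singularities of solutions of the Navier-Stokes equations, J. London Math. Soc. (2) 2 (1970), 535--538.

\bibitem{GS} I. C. Gohberg and E. I. Sigal, An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e, Math. USSR Sb. 13 (1971), 603--625.

\bibitem{JS} H. Jia and V. \v Sver\'ak, Refined asymptotics of the steady Navier Stokes equation around small Landau solutions, arXiv:2605.24200.

\bibitem{KK} H. Kim and H. Kozono, A removable isolated singularity theorem for the stationary Navier-Stokes equations, J. Differential Equations 220 (2006), 68--84.

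\bibitem{Ko} V. A. Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, Trudy Moskov. Mat. Obshch. 16 (1967), 209--292.

\bibitem{KS} A. Korolev and V. \v Sver\'ak, On the large-distance asymptotics of steady state solutions of the Navier-Stokes equations in 3D exterior domains, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 303--313.

\bibitem{KMS} V. A. Kozlov, V. G. Maz'ya and C. Schwab, On singularities of solutions to the Dirichlet problem of hydrodynamics near the vertex of a cone, J. Reine Angew. Math. 456 (1994), 65--97.

\bibitem{KT} H. Kwon and T.-P. Tsai, On bifurcation of self-similar solutions of the stationary Navier-Stokes equations, Commun. Math. Sci. 19 (2021); arXiv:2011.02800.

\bibitem{La} L. D. Landau, A new exact solution of the Navier-Stokes equations, Dokl. Akad. Nauk SSSR 43 (1944), 286--288.

\bibitem{LM} R. B. Lockhart and R. C. McOwen, Elliptic differential operators on noncompact manifolds, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 12 (1985), 409--447.

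\bibitem{MT} H. Miura and T.-P. Tsai, Point singularities of 3D stationary Navier-Stokes flows, J. Math. Fluid Mech. 14 (2012), 33--41; arXiv:0810.2004.

\bibitem{NP} S. A. Nazarov and B. A. Plamenevsky, {\it Elliptic Problems in Domains with Piecewise Smooth Boundaries}, de Gruyter, Berlin, 1994.

\bibitem{Sh} V. L. Shapiro, Isolated singularities for solutions of the nonlinear stationary Navier-Stokes equations, Trans. Amer. Math. Soc. 187 (1974), 335--363.

\bibitem{SZ} Y. Shi and L. Zhang, Rigidity of Landau solution in the rotated self-similar class, arXiv:2609.24261.

\bibitem{SH} V. Shtern and F. Hussain, Instabilities of conical flows causing steady bifurcations, J. Fluid Mech. 366 (1998), 33--85.

\bibitem{Sv} V. \v Sver\'ak, On Landau's solutions of the Navier-Stokes equations, J. Math. Sci. 179 (2011), 208--228.

\bibitem{ST} V. \v Sver\'ak and T.-P. Tsai, On the spatial decay of 3-D steady-state Navier-Stokes flows, Comm. Partial Differential Equations 25 (2000), 2107--2117.

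\end{thebibliography}

\end{document}
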